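\documentclass[11pt, letterpaper]{article}
\usepackage{amsmath, amssymb, amsthm, fullpage, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sr}{\mathrm{rank}_{\pm}}
\newcommand{\HS}{\mathsf{HS}}
\newcommand{\ans}{\operatorname{ans}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1, #2\rangle}

\title{Sign Rank is Not Even Approximately Closed Under Intersection}
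\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bun and Juvekar recently proved that the intersection of two $d$-dimensional halfspaces has sign rank $2^{\Omega(d)}$. This rules out a single low-dimensional linear classifier that makes no mistakes. We determine what can be gained by allowing mistakes, or by combining several classifiers.

Take any fixed number of matrices of sign rank at most $2^{cd/k^2}$, defined on the inputs to $k$ independent halfspace tests of sufficiently high precision. We show that there are one row and $2^k$ columns on which the tests produce every pattern of answers, while each matrix computes a parity of those answers or its negation. It follows that the $\eps$-approximate sign rank of the intersection of two halfspaces is $2^{\Omega(d)}$ for every $\eps<1/4$, although it is $O(d^2)$ at $\eps=1/4$. The best previous lower bound at constant error was $\Omega(d)$. It also follows that an intersection of $k$ halfspaces is not any Boolean function of $k-1$ halfspaces in any feature space of dimension $2^{o(d)}$.

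The proof shows that an arbitrary low-rank kernel, restricted to a suitable rectangle, behaves like a single monomial near the common boundary of the tests. We use a compactness argument, which gives no explicit bound on the precision.
\end{abstract}

\tableofcontents

\section{Introduction}

The sign rank $\sr(A)$ of a $\pm1$-valued matrix $A$ is the least $r$ for which there are vectors $u_P,v_Q\in\R^r$ with $A(P,Q)=\sgn\ip{u_P}{v_Q}$ for all rows $P$ and columns $Q$. Its logarithm equals unbounded-error communication complexity up to an additive constant~\cite{PS86}. When the rows are concepts and the columns are examples, it is the least dimension of a feature space in which every concept becomes a halfspace.

Small sign rank is preserved by XOR, since the representing matrices can be multiplied entrywise. Bun and Juvekar~\cite{BJ26} settled a long-standing question by showing that it is not preserved by AND. They concluded that intersections of two halfspaces have no exact low-dimensional reduction to halfspaces.

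A learning algorithm, however, does not need an exact reduction. Features that allow a halfspace to achieve $1\%$ error would serve nearly as well, and a learner may also combine several halfspaces. These relaxations have real power: it is shown in~\cite{BJ26} that error $1/3$ is achievable in dimension $2d+1$. They also defeat the usual lower bound technique. Forster's method~\cite{For02} normalizes a rank-$r$ matrix and extracts information from its large entries. These may form only a $1/r$ fraction of the matrix, so a classifier that is allowed to err can be wrong on all of them.

Our main result handles both relaxations. It says that in subexponential dimension, nothing can be done with a tuple of halfspaces that could not be done by taking XORs of them.

\begin{definition}
Following~\cite{BJ26}, let $\HS_{M,d}(p,q)=\sgn(\ip pq-1/2)$ for $p,q\in\{-M,\dots,M\}^d$. For $P=(p_1,\dots,p_k)$ and $Q=(q_1,\dots,q_k)$ in $\Dom_M=(\{-M,\dots,M\}^d)^k$, let
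\[
\ans(P,Q)=\big(\HS_{M,d}(p_1,q_1),\dots,\HS_{M,d}(p_k,q_k)\big)\in\bits^k .
\]
For $G:\bits^k\to\bits$, the matrix $G\circ\HS_{M,d}$ has entries $G(\ans(P,Q))$. A \emph{signed parity} is a function $\sigma\mapsto\pm\prod_{i\in S}\sigma_i$, where $S\subseteq[k]$ may be empty.
\end{definition}

\begin{theorem}\label{thm:main}
There are absolute constants $c,c'>0$ with the following property. For all $k,m\ge1$ and $d\ge c'k^3$, there is an $M_0=M_0(k,d,m)$ such that the following holds for every $M\ge M_0$. Let $A_1,\dots,A_m\in\bits^{\Dom_M\times\Dom_M}$ each have sign rank at most $2^{cd/k^2}$. Then there are a row $P$ and columns $(Q_\sigma)_{\sigma\in\bits^k}$ such that
\begin{enumerate}
\item $\ans(P,Q_\sigma)=\sigma$ for every $\sigma$, and
\item for every $j\in[m]$, the function $\sigma\mapsto A_j(P,Q_\sigma)$ is a signed parity.
\end{enumerate}
\end{theorem}

The matrices $A_j$ are not assumed to be related to $\ans$ in any way. Their number $m$ may be far larger than their sign rank, and our applications to approximation use this.

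Theorem~\ref{thm:main} is a statement about the dimension $d$. We obtain no explicit bound on $M_0$, so it does not give a new separation in terms of input length. In particular, it does not subsume the quantitative result of~\cite{BJ26}, where $M=2^{O(d)}$ suffices for one exact classifier.

\subsection{Technical Overview}

\subsubsection{The case of polynomials}

We work with a continuous model in which a row is $x=(a,b)$, a column is $y=(z,s)$, and the $i$th test returns the sign of
\[
t_i=b_i-s_i-\ip{a_i}{z_i}.
\]
Suppose first that each $A_j$ is the sign of a polynomial in $t=(t_1,\dots,t_k)$. Let $t_i=\sigma_i\eta^{\nu_i}$, where the exponents $\nu_i>0$ are linearly independent over the rationals. As $\eta\to0$, one monomial dominates each polynomial, and the sign of a monomial is a signed parity of $\sigma$.

In our setting $A_j$ is the sign of $\ip{u(x)}{v(y)}$ for arbitrary feature maps $u$ and $v$. It need not be a function of $t$, and the maps need not be continuous. Bun and Juvekar average the kernel over all pairs with a given $t$ and obtain a smooth function. This suffices for an exact representation, in which all the averaged values have the same sign. For us the average says little about the signs. We need to find the monomial in the kernel itself.

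\subsubsection{Extracting a monomial from a covariance matrix}

Fix $a$, and assign to the column $y$ the position $(s_i+\ip{a_i}{z_i})_i\in\R^k$. Let $\Sigma(b')$ be the second moment matrix of $v(y)$ over the columns at position $b'$. In high dimension, $\Sigma$ has $\Omega(d)$ continuous derivatives for almost every $a$, however rough $v$ is. For a row $(a,b)$ with feature vector $u$, the quantity $u^{\top}\Sigma(b-t)u$ measures the squared size of the kernel at test values $t$.

Our key step (Lemma~\ref{lem:monomial}) is a fact about smooth positive semidefinite matrix functions. For almost every $b$, if $u^\top\Sigma(b-t)u$ does not vanish to very high order, then there are a monomial $t^\alpha$ and a vector $w$ such that
\[
\ip{u}{v(y)}=t^\alpha\ip{w}{v(y)}+\text{lower order terms}
\]
in mean square, for most small $t$. The reason is that the vectors with a given order of vanishing form a subspace that moves smoothly with $b$, on suitable measurable pieces. We can differentiate this subspace even though we cannot differentiate $u$. On a set of columns where $\ip w{v(y)}$ has a fixed sign and is bounded away from zero, the matrix is then asymptotically a signed parity.

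\subsubsection{Handling one matrix at a time}

The rank bound is used only to limit the order of vanishing. We do this with Forster's theorem and a Taylor estimate, in the manner of~\cite{BJ26}.

After treating $A_1$ we are left with a rectangle that may be extremely small, and we must treat $A_2$ inside it. We therefore pass to a limit as $M\to\infty$, in which only positivity of measure matters. The tests are invariant under a family of shears and dilations. Using these, we zoom in on a point of the common boundary at which both sides of the rectangle have nearly constant density, and apply Forster's theorem there. The two densities cancel from the estimate. Thus the same rank bound works at every step, for any number of steps.

\subsection{Applications}\label{sec:intro-apps}

\paragraph{A Sharp Threshold for Approximate Sign Rank.}
Chornomaz, Moran, and Waknine~\cite{CMW25} defined the $\eps$-approximate sign rank $\sr^{\eps}(A)$. It is the least $r$ for which there are vectors $v_Q\in\R^r$ such that, for every row $P$ and every distribution $\mu$ on columns, some $u\in\R^r$ has $\Pr_{Q\sim\mu}[\sgn\ip u{v_Q}\ne A(P,Q)]\le\eps$. Let
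\[
\eps_G=\min_{\mathcal P}\ \max_{\sigma\in\bits^k}\ \Pr_{\chi\sim\mathcal P}[\chi(\sigma)\ne G(\sigma)],
\]
where $\mathcal P$ ranges over distributions on signed parities. This is exactly the error at which the dimension drops from exponential to polynomial.

\begin{corollary}\label{cor:approx}
Let $G:\bits^k\to\bits$, $d\ge c'k^3$, and $0\le\eps<\eps_G$. For all sufficiently large $M$,
\[
\sr^{\eps}(G\circ\HS_{M,d})>2^{cd/k^2}-1,
\qquad\text{whereas}\qquad
\sr^{\eps_G}(G\circ\HS_{M,d})\le(d+1)^k .
\]
For the AND of two bits, $\eps_G=1/4$. For inner product mod $2$ on an even number $k$ of bits, $\eps_G=1/2-2^{-k/2-1}$.
\end{corollary}

So for every $\eps<1/2$ there is an explicit class, built from a constant number of halfspaces, with VC dimension $O(d)$ and $\eps$-approximate sign rank $2^{\Omega(d)}$.

\paragraph{Randomized Feature Maps.}
Kamath, Montasser, and Srebro~\cite{KMS20} argued that lower bounds for linear methods should allow the feature map to be random as well as approximate. Our bound extends to every countably supported distribution on feature maps. This includes the output of any randomized algorithm that halts with a finite description of its features, whatever its running time.

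\begin{corollary}\label{cor:random}
Let $G,d,\eps$ be as in Corollary~\ref{cor:approx}, and extend $\ans$ to all integer inputs. Let $\varphi:(\Z^d)^k\to\R^r$ be drawn from a countably supported distribution. Suppose that for every $P\in(\Z^d)^k$ and every finitely supported distribution $\mu$ on $(\Z^d)^k$,
\[
\E_\varphi\ \min_{u\in\R^r}\ \Pr_{Q\sim\mu}\big[\sgn\ip u{\varphi(Q)}\ne G(\ans(P,Q))\big]\le\eps .
\]
Then $r>2^{cd/k^2}-1$.
\end{corollary}

\paragraph{Boolean Combinations of Linear Classifiers.}
Queries to matrices of small sign rank are exactly as useful for $G\circ\HS_{M,d}$ as parity queries are for $G$.

\begin{corollary}\label{cor:boolean}
Fix $k$, let $d$ be sufficiently large in terms of $k$, and let $M\ge M_0(k,d,m)$. For $G:\bits^k\to\bits$ and $\Psi:\bits^m\to\bits$, the following are equivalent.
\begin{enumerate}
\item $G\circ\HS_{M,d}=\Psi(A_1,\dots,A_m)$ entrywise, for matrices of sign rank at most $2^{cd/k^2}$.
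\item The same holds for matrices of sign rank at most $(d+1)^k$.
\item $G=\Psi(\chi_1,\dots,\chi_m)$ for signed parities $\chi_1,\dots,\chi_m$.
\end{enumerate}
In particular, for large $M$ and in feature spaces of dimension at most $2^{cd/k^2}$:
\begin{itemize}
\item an intersection of $k$ halfspaces cannot be decided with $k-1$ halfspace queries, even adaptively;
\item a union of two halfspaces is not an intersection of any prescribed number of halfspaces.
\end{itemize}
\end{corollary}

\subsection{Related Work}

\paragraph{Exact Representations of Intersections.}
Sherstov~\cite{She13} proved strong lower bounds on the degree of polynomials that sign-represent an intersection of two halfspaces. For sign rank, Bun, Mande, and Thaler~\cite{BMT21} obtained a quasipolynomial lower bound, and Bun and Juvekar~\cite{BJ26} an exponential one. The latter paper is the closest to ours. We take from it the idea of playing Forster's theorem against the smoothness of averages over slices, and Section~\ref{sec:slices} is a Gaussian counterpart of its spherical estimates. The new ingredients are the monomial lemma of Section~\ref{sec:monomial} and the iteration of Section~\ref{sec:limit}.

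\paragraph{Approximate Sign Rank.}
A Helly-type argument in~\cite{CMW25} gives lower bounds of up to $1/\eps-1$. Bindua, Hatami, Karimi, and Robere~\cite{BHKR26} gave lower bounds in terms of VC dimension and monochromatic rectangles, and non-explicit bounds by counting. Intersections of two halfspaces have VC dimension $O(d)$ and monochromatic rectangles of density $2^{-O(d)}$~\cite{APPRS05}, so those two general bounds cannot exceed $O(d)$ here. Alman and Williams~\cite{AW17} connected the related notion of probabilistic sign rank to threshold circuit lower bounds. That connection concerns input length, and our results do not bear on it.

\paragraph{Fans.}
In real algebraic geometry, a family of $2^k$ orderings on which the sign of every polynomial is a signed parity is called a \emph{fan}. In Br\"ocker's theory, fans control the number of polynomial inequalities needed to describe a set; see~\cite{ABR96}. Theorem~\ref{thm:main} produces the same obstruction when polynomials are replaced by arbitrary features.

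\paragraph{Learning.}
Khot and Saket~\cite{KS11} showed that it is NP-hard to weakly learn an intersection of two halfspaces by a function of a fixed number of halfspaces. Our bounds are unconditional and allow arbitrary features, but they concern representation. Alman, Patel, and Servedio~\cite{APS26} learn this class in time $2^{\widetilde O(\sqrt d)}$, which Lu~\cite{Lu26} improved to $2^{O(\sqrt d)}$. Corollary~\ref{cor:random} shows that no feature map of comparable dimension, generated without seeing the data, allows a halfspace to reach error $0.24$ at every precision.

\subsection{Open Questions}

\begin{itemize}
\item For $k=m=2$, can $\log M_0$ be polynomial in $d$? This would show that a union of two $\mathsf{UPP}^{\mathsf{cc}}$ problems need not be an intersection of two.
\item Does Theorem~\ref{thm:main} hold in a fixed dimension $d$ for every finite sign rank? This strengthens a question from~\cite{HHPTZ22,BJ26}.
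\item Does Corollary~\ref{cor:random} hold for arbitrary distributions on feature maps, or for distributions that depend on $M$?
\end{itemize}

\paragraph{Paper Roadmap.}
Section~\ref{sec:slices} proves the smoothness estimates, and Section~\ref{sec:monomial} proves the monomial lemma. Section~\ref{sec:limit} combines them to treat one matrix inside a given rectangle. Theorem~\ref{thm:main} follows in Section~\ref{sec:main}. Section~\ref{sec:tight} gives the upper bounds, and Section~\ref{sec:apps} derives the corollaries.

\section{Preliminaries}\label{sec:prelim}

We identify $-1$ with ``true.'' We write $|\cdot|$ for the Euclidean norm of a vector, the Frobenius norm of a matrix, and the Lebesgue measure of a set. Matrices are paired by the Frobenius inner product. For a multi-index $\alpha$ we write $|\alpha|=\sum_i\alpha_i$ and $t^\alpha=\prod_it_i^{\alpha_i}$.

\begin{theorem}[Forster~\cite{For02}, Barthe~\cite{Bar98}]\label{thm:forster}
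Let $A$ be a finite sign matrix with $\sr(A)\le r$, and let $\mu$ be a distribution on its columns in which every column has probability less than $1/r$. Then there are unit vectors $u_P,v_Q\in\R^r$ such that $A(P,Q)\ip{u_P}{v_Q}>0$ for all $P,Q$, and $\E_{Q\sim\mu}[v_Qv_Q^\top]=I/r$.
\end{theorem}

This form follows by perturbing the column vectors into general position and putting them in radial isotropic position with weights $\mu$.

\paragraph{Differentiation.}
We use the Lebesgue differentiation theorem for non-isotropic dilations~\cite[Chapter I]{Ste93}. Fix $\nu_1,\dots,\nu_N>0$ and a bounded measurable $f$ on $\R^N$. Then for almost every $x$,
\begin{equation}\label{eq:lebesgue}
\lim_{\eta\to0}\ \E_\xi\big|f\big(x+(\eta^{\nu_1}\xi_1,\dots,\eta^{\nu_N}\xi_N)\big)-f(x)\big|=0,
\end{equation}
where $\xi$ is uniform on $[-1,1]^N$. Since $f$ is bounded, truncation shows that \eqref{eq:lebesgue} also holds for a standard Gaussian $\xi$.

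\paragraph{Ultraproducts.}
Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. For a compact box $X\subset\R^N$, let $\bX$ be the set of sequences $(x_M)$ in $X$, identified when they agree for $\mathcal U$-most $M$. A sequence of measurable sets $S_M\subseteq X$ defines the \emph{internal set} $\{(x_M):x_M\in S_M\text{ for $\mathcal U$-most }M\}$. The \emph{Loeb measure} $\lambda$ is a finite, countably additive measure on $\bX$ with the following properties~\cite{Loe75,ES12}.
\begin{itemize}
\item Internal sets are measurable, and each measurable set differs from an internal set by a null set.
\item If $F_M:X\to\R$ are measurable and uniformly bounded, then $F((x_M))=\lim_{\mathcal U}F_M(x_M)$ is measurable, and $\int F\dd\lambda=\lim_{\mathcal U}\int F_M$.
\end{itemize}
It follows that the map $\mathrm{st}((x_M))=\lim_{\mathcal U}x_M$ pushes $\lambda$ forward to Lebesgue measure on $X$. We evaluate functions on $X$ at points of $\bX$ by composing with $\mathrm{st}$. For a bounded measurable $F$ on $\bX$, scalar- or matrix-valued, let $\overline F$ be the density on $X$ defined by
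\[
\int_{\bX}\phi\,F\dd\lambda=\int_X\phi\,\overline F\qquad\text{for all bounded Borel }\phi:X\to\R .
\]
We extend $\overline F$ by zero outside $X$. If $|F|\le\one_S$, then $|\overline F|\le\overline{\one_S}$ almost everywhere.

\section{Derivatives of Slice Averages}\label{sec:slices}

Let $n=d-2$ and $J=\lfloor n/16\rfloor$. We take $c'$ large enough that $J\ge2$. Let $X=Y=[-1,1]^{kn}\times[-1,1]^k$. We write $x=(a,b)$ and $y=(z,s)$, where $a,z\in(\R^n)^k$ and $b,s\in\R^k$. Put
\[
a\cdot z=(\ip{a_i}{z_i})_{i\in[k]},\qquad t(x,y)=b-s-a\cdot z .
\]
For a bounded measurable $g$ vanishing outside $Y$, scalar- or matrix-valued, define
\[
\Rad g(a,b)=\int g(z,\,b-a\cdot z)\dd z .
\]
A change of variables gives, for every $x=(a,b)$ and every bounded Borel $\phi$,
\begin{equation}\label{eq:push}
\int\phi(t(x,y))\,g(y)\dd y=\int_{\R^k}\phi(t)\,\Rad g(a,b-t)\dd t .
\end{equation}

\subsection{Smoothness}

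Let $\gamma$ be the standard Gaussian measure on $(\R^n)^k$, and let $\kappa(\theta)=\prod_{i=1}^k(1+4\theta_i^2)^{-n/8}$ for $\theta\in\R^k$.

\begin{lemma}\label{lem:kernel}
The integral operator on $L^2(\gamma)$ with kernel $e^{\mathrm i\ip\theta{a\cdot z}}$ has norm at most $\kappa(\theta)$. Moreover,
\begin{equation}\label{eq:moments}
\int(1+\|\theta\|_\infty)^{3J}\kappa(\theta)\dd\theta<\infty
\qquad\text{and}\qquad
\int\|\theta\|_\infty^{2J}\kappa(\theta)\dd\theta\le4^{-J}(\pi/2)^k .
\end{equation}
\end{lemma}

\begin{proof}
The operator is a tensor product of $kn$ one-dimensional operators $K$, with kernels $e^{\mathrm i\theta_iaz}$. The kernel of $KK^*$ is $e^{-\theta_i^2(a-a')^2/2}$. Bounding the norm of $KK^*$ by its Hilbert--Schmidt norm gives
\[
\|K\|^4\le\E_{a,a'}e^{-\theta_i^2(a-a')^2}=(1+4\theta_i^2)^{-1/2}.
\]
This proves the first claim. The first integral in \eqref{eq:moments} converges because $n/4\ge4J\ge3J+2$. For the second, we have $\|\theta\|_\infty^{2J}\sqrt{\kappa(\theta)}\le4^{-J}$ and $\int\sqrt\kappa\le\big(\int_\R(1+4\xi^2)^{-1}\dd\xi\big)^k=(\pi/2)^k$.
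\end{proof}

The norm bound also applies to matrix-valued functions, by summing over their entries.

\begin{lemma}\label{lem:smooth}
Let $g$ be bounded and measurable, and vanish outside $Y$. For almost every $a$, the function $\Rad g(a,\cdot)$ agrees almost everywhere with a $C^{3J}$ function. Its derivatives through order $3J$ are Borel functions of $(a,b)$, and are bounded by a locally integrable function of $a$.
\end{lemma}

\begin{proof}
The Fourier transform of $\Rad g(a,\cdot)$ is
\[
\widehat{\Rad g}(a,\theta)=\int e^{-\mathrm i\ip\theta{a\cdot z}}\Big(\int g(z,s)e^{-\mathrm i\ip\theta s}\dd s\Big)\dd z .
\]
The inner integral, divided by the Gaussian density of $z$, is bounded uniformly in $z$ and $\theta$. By Lemma~\ref{lem:kernel}, $\widehat{\Rad g}(\cdot,\theta)$ has norm $O(\kappa(\theta))$ in $L^2(\gamma)$. By Minkowski's inequality and \eqref{eq:moments}, the function
\[
a\mapsto\int(1+\|\theta\|_\infty)^{3J}\,|\widehat{\Rad g}(a,\theta)|\dd\theta
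\]
lies in $L^2(\gamma)$. Fourier inversion gives all the claims wherever this function is finite.
\end{proof}

From now on $\Rad g$ denotes this smooth version. If $g$ is positive semidefinite, then by continuity so is $\Rad g(a,b)$, for almost every $a$ and \emph{every} $b$.

\subsection{The Order of Vanishing}

A \emph{flag} is a pair $x^0=(a^0,b^0)$, $y^0=(z^0,s^0)$ with $t(x^0,y^0)=0$. The \emph{window} of radius $\rho>0$ at this flag is the pair of probability densities $\omega_X,\omega_Y$ of the random points
\begin{equation}\label{eq:window}
x=(a^0+\rho a',\ b^0+\rho\,a'\cdot z^0+\rho^2b'),\qquad
y=(z^0+\rho z',\ s^0-\rho\,a^0\cdot z'+\rho^2s'),
\end{equation}
where $a',b',z',s'$ are independent standard Gaussians. These densities are positive, bounded, and continuous. The terms linear in $\rho$ cancel from $t$, so
\[
t(x,y)=\rho^2t',\qquad\text{where }t'=b'-s'-a'\cdot z' .
\]
Set
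\[
\delta=J^k4^{-J}+2k\exp\big(-J^2/(32k^2n)\big),\qquad r=\lfloor2^{cd/k^2}\rfloor .
\]
Since $J\ge n/32$, we can fix the absolute constants $c$ and $c'$ so that
\begin{equation}\label{eq:delta}
\delta<\frac1{16r}\qquad\text{whenever }d\ge c'k^3 .
\end{equation}

\begin{lemma}\label{lem:order}
Let $f,g$ be bounded measurable $\R^{r\times r}$-valued functions vanishing outside $X$ and $Y$ respectively. Fix a window, and let $\Sigma=\Rad(\omega_Yg)$. Suppose that
\[
\int\ip{f(x)}{\partial_b^\beta\Sigma(x)}\,\omega_X(x)\dd x=0\qquad\text{for all }|\beta|<2J .
\]
Then $\big|\ip{\int f\omega_X}{\int g\,\omega_Y}\big|\le\delta\,\|f\|_\infty\|g\|_\infty$.
\end{lemma}

\begin{proof}
We may assume that $|f|,|g|\le1$. Let
\[
H(\tau)=\int\ip{f(a,b)}{\Sigma(a,b-\tau)}\,\omega_X(a,b)\dd a\dd b .
\]
Lemma~\ref{lem:smooth} lets us differentiate under the integral, so all derivatives of $H$ of order less than $2J$ vanish at $0$. By \eqref{eq:push}, $H$ is the density of $t(x,y)$ under the window, weighted by $\ip{f(x)}{g(y)}$. Thus $H_1(\tau)=\rho^{2k}H(\rho^2\tau)$ is the weighted density of $t'$, and the quantity we must bound is $|\int H_1|$.

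The Fourier transform of $H_1$ is $\E[\ip{f(x)}{g(y)}e^{-\mathrm i\ip\theta{b'-s'-a'\cdot z'}}]$. Integrating out $b'$ and $s'$ leaves a function of $a'$ and a function of $z'$, each of norm at most $1$, paired through the kernel of Lemma~\ref{lem:kernel}. Hence $|\widehat{H_1}(\theta)|\le\kappa(\theta)$. Let $T=J/(2k)$. For $\|\tau\|_\infty\le T$, Taylor's theorem and \eqref{eq:moments} give
\[
|H_1(\tau)|\le\frac1{(2\pi)^k}\int\frac{|\ip\theta\tau|^{2J}}{(2J)!}\,\kappa(\theta)\dd\theta
\le\frac{(kT)^{2J}4^{-J}}{(2J)!}\le\Big(\frac e8\Big)^{2J}\le4^{-J}.
\]
So the box $[-T,T]^k$ contributes at most $J^k4^{-J}$ to $|\int H_1|$.

The complement of the box contributes at most $\Pr[\|t'\|_\infty>T]$. For $|\xi|\le1/2$ we have $\E e^{\xi t'_i}=e^{\xi^2}(1-\xi^2)^{-n/2}\le e^{2n\xi^2}$. Markov's inequality with $\xi=\pm T/(4n)$ and a union bound give $\Pr[\|t'\|_\infty>T]\le2k\exp(-T^2/(8n))$. This is the second term of $\delta$.
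\end{proof}

\section{Monomials from Smooth Covariance Matrices}\label{sec:monomial}

Fix $\nu_1,\dots,\nu_k\in[1,1+1/J]$ that are linearly independent over $\mathbb Q$. For $0<\eta\le1$, let
\[
B_\eta=\{t\in\R^k:|t_i|\le\eta^{\nu_i}\text{ for all }i\}.
\]
In this section, $\Sigma$ is any $C^{3J}$ map from $\R^k$ to the positive semidefinite $r\times r$ matrices. It defines seminorms $\|u\|_b=(u^\top\Sigma(b)u)^{1/2}$. For $0\le j\le J$, let
\[
U_j(b)=\{u\in\R^r:\|u\|_{b-t}=O(|t|^j)\text{ as }t\to0\}.
\]
These are linear subspaces, and $\R^r=U_0(b)\supseteq\dots\supseteq U_J(b)$. By Taylor's theorem, $u\in U_j(b)$ if and only if all derivatives of $u^\top\Sigma u$ of order less than $2j$ vanish at $b$.

\begin{lemma}[Monomial lemma]\label{lem:monomial}
For almost every $b\in\R^k$ there is a Borel set $E^*\subseteq\R^k$ with
\[
|\{t\in B_\eta:b-t\notin E^*\}|=o(|B_\eta|)\qquad\text{as }\eta\to0,
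\]
for which the following holds. For every $u\notin U_J(b)$, there are a multi-index $\alpha$ and a vector $w$ such that $\|w\|_b>0$ and
\begin{equation}\label{eq:monomial}
\sup\big\{\|u-t^\alpha w\|_{b-t}:\ t\in B_\eta,\ b-t\in E^*\big\}=o\big(\eta^{\ip\nu\alpha}\big).
\end{equation}
\end{lemma}

\subsection{The Subspaces Move Smoothly}

Partition $\R^k$ into finitely many \emph{pieces} according to the dimensions of $U_0(b),\dots,U_J(b)$. A piece may have positive measure and empty interior.

\begin{lemma}\label{lem:projector}
Let $E$ be a piece and let $0\le j\le J$. There is a symmetric matrix function $\Pi_j$ of class $C^{3J-2j}$, defined on an open set containing $E$, such that $\Pi_j(b)$ is the orthogonal projection onto $U_j(b)$ for every $b\in E$.
\end{lemma}

\begin{proof}
Take $\Pi_0=I$, and suppose that $\Pi_j$ has been constructed for some $j<J$. For $b\in E$ and $u\in U_j(b)$, the degree-$2j$ Taylor form of $u^\top\Sigma u$ at $b$ is nonnegative. If it is zero, then the form of degree $2j+1$ is both odd and nonnegative, so it is zero too. Thus $u\in U_{j+1}(b)$ exactly when the degree-$2j$ form has Gaussian average zero. Let
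\[
T_j(b)=\E_{\xi\sim N(0,I_k)}\big[\ip\xi\nabla^{2j}\Sigma(b)\big],\qquad S=\Pi_jT_j\Pi_j+I-\Pi_j .
\]
Then for $b\in E$, the matrix $S(b)$ is positive semidefinite with kernel $U_{j+1}(b)$. In particular, it has constant rank $\ell$ on $E$.

Let $e_i(S)$ be the $i$th elementary symmetric function of the eigenvalues of $S$, which is a polynomial in its entries. On the open set where $e_\ell(S)\ne0$, define
\[
\Pi_{j+1}=\frac1{e_\ell(S)}\sum_{i=0}^\ell(-1)^ie_{\ell-i}(S)\,S^i .
\]
This function is as smooth as $S$. On $E$ it equals $\prod_\mu(I-S/\mu)$, where $\mu$ runs over the $\ell$ nonzero eigenvalues of $S$. That product is the projection onto $\ker S$.
\end{proof}

The same recursion shows that the projections onto $U_j(b)$, and hence the pieces, depend in a Borel manner on the derivatives of $\Sigma$ at $b$.

\subsection{Proof of Lemma~\ref{lem:monomial}}

We use the following observation twice.
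\begin{quote}
($*$) Let $F$ be $C^\ell$ near $b_0$. If $F(b)=O(|b-b_0|^\ell)$ as $b\to b_0$ within a set of density one at $b_0$, then all derivatives of $F$ of order less than $\ell$ vanish at $b_0$.
\end{quote}
Indeed, otherwise the lowest nonzero Taylor form, of some degree $\ell'<\ell$, has size $\Omega(|b-b_0|^{\ell'})$ on an open cone. That cone meets the set arbitrarily close to $b_0$.

For each piece $E$, let $E^*$ consist of the points of $E$ at which $E$ has density one, both for Euclidean balls and for the boxes $B_\eta$. By \eqref{eq:lebesgue}, $E\setminus E^*$ is null. So $E^*$ also has density one, in both senses, at each of its points. It suffices to prove the lemma for $b\in E^*$. Let $j<J$ be such that $u\in U_j(b)\setminus U_{j+1}(b)$, and write $\Pi=\Pi_j$. Since $3J-2j\ge j+1$, the function $\Pi$ is $C^{j+1}$.

\paragraph{Step 1: The low derivatives of $\Pi$ are invisible.}
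Let $b_0\in E^*$. For $b'\in E$ and any unit vector $v$, we have $\Pi(b')v\in U_j(b')$. The derivatives of $\Sigma$ of order $2j$ are locally bounded, so Taylor expansion at $b'$ gives $\|\Pi(b')v\|_{b_0}=O(|b'-b_0|^j)$, uniformly in $v$ and in $b'\in E$ near $b_0$. Applying ($*$) to the function $b'\mapsto\Sigma(b_0)^{1/2}\Pi(b')$, we obtain
\begin{equation}\label{eq:invisible}
\Sigma(b_0)^{1/2}\,\partial^\beta\Pi(b_0)=0\qquad\text{for all }b_0\in E^*\text{ and }|\beta|<j .
\end{equation}

\paragraph{Step 2: A homogeneous approximation.}
Let $t$ be small with $b_0=b-t\in E^*$. Expand $u=\Pi(b)u$ about $b_0$:
\[
u=\sum_{|\beta|\le j}\frac{t^\beta}{\beta!}\,\partial^\beta\Pi(b_0)u+O(|t|^{j+1}).
\]
By \eqref{eq:invisible}, the terms with $|\beta|<j$ have seminorm zero at $b_0$. In the terms with $|\beta|=j$, replacing $b_0$ by $b$ costs $O(|t|^{j+1})$. Setting $w_\beta=\partial^\beta\Pi(b)u/\beta!$, we get
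\begin{equation}\label{eq:homog}
\Big\|u-\sum_{|\beta|=j}t^\beta w_\beta\Big\|_{b-t}=O(|t|^{j+1})\qquad\text{for }b-t\in E^* .
\end{equation}

\paragraph{Step 3: One term dominates.}
If $\|w_\beta\|_b=0$, then the nonnegative function $w_\beta^\top\Sigma w_\beta$ vanishes to second order at $b$, so $\|t^\beta w_\beta\|_{b-t}=O(|t|^{j+1})$. We may therefore delete all such terms from \eqref{eq:homog}. Some term must remain. Otherwise $u^\top\Sigma(b-t)u=O(|t|^{2j+2})$ for $b-t\in E^*$, and ($*$) would give $u\in U_{j+1}(b)$.

Among the remaining indices, let $\alpha$ minimize $\ip\nu\alpha$, and let $w=w_\alpha$. The minimizer is unique by the choice of $\nu$. For $t\in B_\eta$, each other remaining term is $O(\eta^{\ip\nu\beta})=o(\eta^{\ip\nu\alpha})$. The error in \eqref{eq:homog} is $O(\eta^{j+1})$, and $\ip\nu\alpha\le j+j/J<j+1$. This proves \eqref{eq:monomial}. \qed

\medskip
We will apply the lemma to a Borel family $\Sigma(a,\cdot)$. The exceptional set is defined by limits of densities of the pieces, and $w$ is given by explicit formulas in $u$ and the derivatives of $\Sigma$. So the exceptional pairs $(a,b)$ form a Borel set, which is null by Fubini's theorem, and $w$ is a Borel function of $(a,b,u)$.

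\section{Low-Rank Matrices in the Limit}\label{sec:limit}

Let $[\cdot]$ denote coordinatewise rounding to a nearest integer, with ties broken by a fixed rule. Define $P_M:X\to\Dom_M$ and $Q_M:Y\to\Dom_M$ by taking their $i$th blocks to be
\[
p_i=\big([Mb_i],\,-M,\,-[Ma_i]\big),\qquad q_i=\big(M,\,[Ms_i],\,[Mz_i]\big).
\]
These vectors have $n+2=d$ coordinates, and
\begin{equation}\label{eq:round}
\ip{p_i}{q_i}-1/2=M^2t_i(x,y)+O(dM).
\end{equation}

Throughout this section, $(A_M)_{M\ge1}$ is a sequence of sign matrices on $\Dom_M\times\Dom_M$ with $\sr(A_M)\le r$. Its \emph{limit} is the function
\[
\bA:\bX\times\bY\to\bits,\qquad \bA(x,y)=\lim_{\mathcal U}A_M(P_M(x_M),Q_M(y_M)).
\]
For each $x$, the set $\{y:\bA(x,y)=1\}$ is internal, and hence measurable. We continue to write $(a,b)$ for $\mathrm{st}(x)$. For a measurable $C\subseteq\bY$, let
\[
D_C=\Rad\,\overline{\one_C}.
\]
By \eqref{eq:push}, as $y$ ranges over $C$, the vector $t(x,y)$ has density $t\mapsto D_C(a,b-t)$. This density is at most $2^{kn}$.

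\begin{definition}
A pair of measurable sets $R\subseteq\bX$ and $C\subseteq\bY$ is an \emph{active rectangle} if $\lambda(R)>0$ and $D_C(x)>0$ for almost every $x\in R$. We say that $\bA$ is \emph{resolved} at $(x,C)$ if there is a signed parity $\chi$ such that, as $\eta\to0$,
\[
\lambda\big\{y\in C:\ t(x,y)\in B_\eta,\ \bA(x,y)\ne\chi(\sgn t(x,y))\big\}=o(|B_\eta|).
\]
\end{definition}

Here $\sgn$ is applied coordinatewise, and we ignore the null set of $y$ for which some $t_i$ is zero. If $\bA$ is resolved at $(x,C)$, then it is resolved at $(x,C')$ for every measurable $C'\subseteq C$.

\begin{proposition}\label{prop:resolve}
For every active rectangle $(R,C)$, there is an active rectangle $(R',C')$ with $R'\subseteq R$ and $C'\subseteq C$ such that $\bA$ is resolved at $(x,C')$ for every $x\in R'$.
\end{proposition}

\subsection{Forster's Theorem in a Window}

\begin{lemma}\label{lem:window}
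Let $(R,C)$ be active. There are measurable sets $R_1\subseteq R$ and $C_1\subseteq C$ with $\lambda(R_1)>0$, measurable maps $u:\bX\to\mathbb S^{r-1}$ and $v:\bY\to\mathbb S^{r-1}$, and a window, such that:
\begin{enumerate}
\item $\bA(x,y)\ip{u(x)}{v(y)}\ge0$ for all $x$ and $y$.
\item Let $\Sigma=\Rad\big(\omega_Y\overline{\one_{C_1}vv^\top}\big)$. For every $x\in R_1$, the function $\Sigma(a,\cdot)$ is $C^{3J}$, and $u(x)\notin U_J(b)$ with respect to this function.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Choosing the window.}
Flags can be parametrized by $(a,b,z)$ or by $(a,z,s)$, and the two parametrizations give the same Lebesgue measure. Since $(R,C)$ is active,
\[
\int\overline{\one_R}(a,b)\,\overline{\one_C}(z,b-a\cdot z)\dd a\dd b\dd z=\int_RD_C\dd\lambda>0 .
\]
So on a set of flags $(x^0,y^0)$ of positive measure, both $p=\overline{\one_R}(x^0)$ and $q=\overline{\one_C}(y^0)$ are positive.

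For fixed $z^0$, the coordinates $(a,\,b-a\cdot z^0)$ turn the first map in \eqref{eq:window} into a dilation about $x^0$, with exponents $1$ and $2$. For fixed $a^0$, the coordinates $(z,\,s+a^0\cdot z)$ do the same for the second map. By \eqref{eq:lebesgue} and Fubini's theorem, almost every flag satisfies
\[
\int|\overline{\one_R}-p|\,\omega_X\to0\qquad\text{and}\qquad\int|\overline{\one_C}-q|\,\omega_Y\to0\qquad\text{as }\rho\to0 .
\]
Fix such a flag with $p,q>0$. Let
\[
R_0=\{x\in R:\overline{\one_R}(x)\le2p\},\qquad C_1=\{y\in C:\overline{\one_C}(y)\le2q\}.
\]
Then $\overline{\one_{R_0}}\le2p$ and $|\overline{\one_{R_0}}-p|\le|\overline{\one_R}-p|$ almost everywhere, and likewise for $C_1$. We can therefore fix $\rho$ so small that
\[
p':=\int\overline{\one_{R_0}}\,\omega_X\ge p/2,\qquad q':=\int\overline{\one_{C_1}}\,\omega_Y\ge q/2 .
\]

\emph{Choosing the vectors.}
Let $S_M\subseteq Y$ define an internal set that equals $C_1$ up to a null set. Let $\mu_M$ be the distribution of $Q_M(y)$ when $y$ has density proportional to $\omega_Y\one_{S_M}$. Along $\mathcal U$, the normalizing constants tend to $q'>0$, while the volumes of the fibers of $Q_M$ tend to zero uniformly. Hence for $\mathcal U$-most $M$, all atoms of $\mu_M$ are smaller than $1/r$. Apply Theorem~\ref{thm:forster} to $A_M$ and $\mu_M$. Compose the resulting unit vectors with $P_M$ and $Q_M$, and let $u$ and $v$ be their limits along $\mathcal U$. Item~1 is immediate.

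\emph{Bounding the order of vanishing.}
Let $f=\overline{\one_{R_0}uu^\top}$ and $g=\overline{\one_{C_1}vv^\top}$. Then $\|f\|_\infty\le2p$ and $\|g\|_\infty\le2q$. The matrix $\int f\omega_X$ has trace $p'$, and isotropy gives $\int g\,\omega_Y=(q'/r)I$. By \eqref{eq:delta},
\[
\Big\langle\int f\omega_X,\int g\,\omega_Y\Big\rangle=\frac{p'q'}r\ge\frac{pq}{4r}>4pq\,\delta\ge\delta\|f\|_\infty\|g\|_\infty .
\]
So the hypothesis of Lemma~\ref{lem:order} fails. That is, for some $|\beta|<2J$,
\[
\int_{R_0}u(x)^\top\partial_b^\beta\Sigma(x)\,u(x)\ \omega_X(x)\dd\lambda(x)\ne0 .
\]
Let $R_1$ be the set of $x\in R_0$ at which $\Sigma(a,\cdot)$ is $C^{3J}$ and the integrand is nonzero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:resolve}}

Take $R_1,C_1,u,v,\Sigma$ from Lemma~\ref{lem:window}. For each open ball $O\subset\R^r$ with rational center and radius, let $C_O=\{y\in C_1:v(y)\in O\}$. There are countably many such balls. After deleting a null set from $R_1$, we may thus assume for every $x\in R_1$ that $D_{C_1}(a,\cdot)$ and all the functions $D_{C_O}(a,\cdot)$ are continuous, and that Lemma~\ref{lem:monomial} applies to $\Sigma(a,\cdot)$ at $b$. Let $E^*$, $\alpha$, and $w=w(x)$ be what that lemma provides for $u(x)$.

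\paragraph{Choosing the columns.}
Call a rational ball $O$ \emph{good for $x$} if
\[
\inf_{v'\in O}|\ip{w(x)}{v'}|>0\qquad\text{and}\qquad D_{C_O}(x)>0 .
\]
We claim that every $x\in R_1$ has a good ball. Suppose that $x$ does not, and let $\xi>0$. Cover the compact set $\{v'\in\mathbb S^{r-1}:|\ip w{v'}|\ge\xi\}$ by rational balls $O_1,\dots,O_N$ on which $|\ip w{\cdot}|\ge\xi/2$. None of these is good, so $D_{C_{O_i}}(x)=0$ for every $i$. Pointwise on $\bY$ we have
\[
\omega_Y\one_{C_1}\ip wv^2\le\|\omega_Y\|_\infty\Big(\xi^2\one_{C_1}+|w|^2\sum_{i=1}^N\one_{C_{O_i}}\Big).
\]
Push both sides forward under $y\mapsto t(x,y)$. The resulting densities are continuous, so the inequality between them holds at $t=0$. It reads
\[
w^\top\Sigma(a,b)w\le\|\omega_Y\|_\infty\,\xi^2D_{C_1}(x).
\]
Letting $\xi\to0$ contradicts $\|w\|_b>0$, which proves the claim.

For each $O$, the set of rows for which $O$ is good is measurable. So a single ball $O$ is good for all $x$ in some set $R'\subseteq R_1$ of positive measure. With $C'=C_O$, the rectangle $(R',C')$ is active.

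\paragraph{Determining the signs.}
Fix $x\in R'$, write $u=u(x)$, and let $\zeta=\inf_{v'\in O}|\ip w{v'}|>0$. Since $O$ is connected, $\ip w{\cdot}$ has a constant sign $\varsigma$ on it. We show that $\bA$ is resolved at $(x,C')$ by the signed parity $\chi(\sigma)=\varsigma\,\sigma^\alpha$.

For $\xi>0$, let
\[
W_\eta=\big\{t\in B_\eta:\ b-t\in E^*,\ |t^\alpha|\ge\xi\eta^{\ip\nu\alpha}\big\}.
\]
Let $\psi(\xi)$ be the fraction of $[-1,1]^k$ on which $|t^\alpha|<\xi$. Then $|B_\eta\setminus W_\eta|\le(\psi(\xi)+o(1))|B_\eta|$. So the columns with $t(x,y)\in B_\eta\setminus W_\eta$ have measure at most $2^{kn}(\psi(\xi)+o(1))|B_\eta|$.

Now let $y\in C'$ have $t=t(x,y)\in W_\eta$. The number $t^\alpha\ip w{v(y)}$ has sign $\chi(\sgn t)$ and magnitude at least $\zeta\xi\eta^{\ip\nu\alpha}$. If $\bA(x,y)\ne\chi(\sgn t)$, then by Lemma~\ref{lem:window} the number $\ip u{v(y)}$ is zero or has the opposite sign. In that case
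\[
|\ip{u-t^\alpha w}{v(y)}|\ge\zeta\xi\eta^{\ip\nu\alpha}.
\]
Let $\omega_0>0$ be the minimum of $\omega_Y$ on $Y$. By Markov's inequality and \eqref{eq:push}, the measure of the set of such $y$ is at most
\[
\frac1{\omega_0\zeta^2\xi^2\eta^{2\ip\nu\alpha}}\int_{W_\eta}\|u-t^\alpha w\|_{b-t}^2\dd t .
\]
By \eqref{eq:monomial}, this is $o(|B_\eta|)$.

Altogether, the columns in $C'$ with $t(x,y)\in B_\eta$ on which $\bA$ disagrees with $\chi$ have measure at most $(2^{kn}\psi(\xi)+o(1))|B_\eta|$. Since $\xi$ was arbitrary and $\psi(\xi)\to0$ as $\xi\to0$, this measure is $o(|B_\eta|)$. \qed

\section{Proof of the Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for some $k,d,m$. A counterexample on $\Dom_M$ restricts to a counterexample on $\Dom_{M'}$ for each $M'\le M$. So for every $M$ there are matrices $A_{1,M},\dots,A_{m,M}$ of sign rank at most $r$ for which the conclusion fails. Let $\bA_1,\dots,\bA_m$ be their limits.

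The set of flags in $X\times Y$ has positive measure, so the rectangle $(\{x:D_{\bY}(x)>0\},\bY)$ is active. Apply Proposition~\ref{prop:resolve} to $\bA_1,\dots,\bA_m$ in turn. Since being resolved passes to subsets of the columns, we obtain an active rectangle $(R,C)$ such that every $\bA_j$ is resolved at $(x,C)$ for every $x\in R$.

Choose $x\in R$ for which $D_C(a,\cdot)$ is continuous and positive at $b$. Let $\chi_1,\dots,\chi_m$ be the signed parities that resolve the matrices at $(x,C)$. For each $\sigma\in\bits^k$,
\[
\lambda\{y\in C:\ t(x,y)\in B_\eta,\ \sgn t(x,y)=\sigma\}=\big(2^{-k}D_C(x)+o(1)\big)|B_\eta| .
\]
Among these columns, the ones with $\bA_j(x,y)\ne\chi_j(\sigma)$ for some $j$ have measure $o(|B_\eta|)$. Taking $\eta$ small, we find columns $y^\sigma$ such that
\[
\sgn t(x,y^\sigma)=\sigma\qquad\text{and}\qquad\bA_j(x,y^\sigma)=\chi_j(\sigma)\qquad\text{for all }\sigma\text{ and }j .
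\]

Each $t_i(x,y^\sigma)$ is a nonzero real number, and there are finitely many conditions. By \eqref{eq:round} and the definition of the limits, for $\mathcal U$-most $M$ the row $P=P_M(x_M)$ and the columns $Q_\sigma=Q_M(y^\sigma_M)$ satisfy
\[
\ans(P,Q_\sigma)=\sigma\qquad\text{and}\qquad A_{j,M}(P,Q_\sigma)=\chi_j(\sigma)\qquad\text{for all }\sigma\text{ and }j .
\]
This contradicts the choice of the matrices $A_{j,M}$.
\end{proof}

\section{On the Tightness of Our Bounds}\label{sec:tight}

Every signed parity is available in polynomial dimension, using one common feature map.

\begin{lemma}\label{lem:upper}
Let $\varphi(Q)=\bigotimes_{i=1}^k(q_i,1)\in\R^{(d+1)^k}$. For every row $P$ and every signed parity $\chi$, there is a vector $u$ with $\sgn\ip u{\varphi(Q)}=\chi(\ans(P,Q))$ for all $Q$.
\end{lemma}

\begin{proof}
The function $\pm\prod_{i\in S}(\ip{p_i}{q_i}-1/2)$ is linear in $\varphi(Q)$ and never vanishes.
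\end{proof}

\begin{lemma}\label{lem:bent}
If every Fourier coefficient of $G$ has magnitude $2^{-k/2}$, then $\eps_G=1/2-2^{-k/2-1}$.
\end{lemma}

\begin{proof}
For uniform $\sigma$, each signed parity has correlation at most $2^{-k/2}$ with $G$. This gives the lower bound. For the upper bound, choose $S\subseteq[k]$ uniformly and take $\chi(\sigma)=\sgn(\widehat G(S))\prod_{i\in S}\sigma_i$. Then $\E[\chi(\sigma)]=2^{-k/2}G(\sigma)$ for every $\sigma$.
\end{proof}

Lemma~\ref{lem:bent} applies to $\sigma_1\wedge\sigma_2=(1+\sigma_1+\sigma_2-\sigma_1\sigma_2)/2$. It also applies to inner product mod $2$, which is a product of such functions on disjoint pairs of variables.

Finally, $M_0$ must grow with $m$ when $k\ge2$. The bits in the binary encodings of $P$ and $Q$ form $O(kd\log(2M+1))$ matrices of sign rank one. Every matrix, including $G\circ\HS_{M,d}$, is a function of these. More concretely, if the matrices include the indicator of each individual column, then one of them restricts to the indicator of a single $\sigma$, which is not a signed parity.

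\section{Applications}\label{sec:apps}

\subsection{Approximate and Randomized Feature Maps}

\begin{lemma}\label{lem:finite}
Let $d\ge c'k^3$, $0\le\eps'<\eps_G$, $N\ge1$, and $r'+1\le2^{cd/k^2}$. The following holds for all sufficiently large $M$. For all maps $\varphi_1,\dots,\varphi_N:\Dom_M\to\R^{r'}$ and every probability vector $(\pi_1,\dots,\pi_N)$, there are a row $P$ and a distribution $\mu$ on $\Dom_M$ with
\[
\sum_{i=1}^N\pi_i\min_u\Pr_{Q\sim\mu}\big[\sgn\ip u{\varphi_i(Q)}\ne G(\ans(P,Q))\big]>\eps' .
\]
\end{lemma}

\begin{proof}
Let $\sgn_+$ agree with $\sgn$ except that $\sgn_+(0)=1$. Using it in place of $\sgn$ can only reduce errors. Let $\xi=(\eps_G-\eps')/2$. Homogeneous halfspaces in $\R^{r'}$ have VC dimension at most $r'$. So by~\cite{VC71} there is an $\ell=\ell(r',\xi)$ such that every distribution on $\R^{r'}$ is approximated within $\xi$, on all such halfspaces, by the uniform distribution on some multiset of $\ell$ points. Crucially, $\ell$ does not depend on $M$. Let $M\ge M_0(k,d,N\ell)$.

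Suppose that the conclusion fails, and fix a row $P$. Consider the zero-sum game in which one player picks $(u_1,\dots,u_N)$, the other picks $Q$, and the first player pays
\[
\sum_i\pi_i\,\one\big[\sgn_+\ip{u_i}{\varphi_i(Q)}\ne G(\ans(P,Q))\big].
\]
There are finitely many sign patterns, so the minimax theorem gives a distribution on tuples whose expected payment is at most $\eps'$ for every $Q$. Replace its $i$th marginal by a multiset $u_{i,1}(P),\dots,u_{i,\ell}(P)$ as above. Doing this for every $P$ defines $N\ell$ matrices
\[
A_{i,j}(P,Q)=\sgn_+\ip{u_{i,j}(P)}{\varphi_i(Q)} .
\]
Each has sign rank at most $r'+1$, since adding a small positive constant removes the ties. Give $A_{i,j}$ the weight $\pi_i/\ell$. At every entry, the matrices that disagree with $G\circ\HS_{M,d}$ have total weight at most $\eps'+\xi<\eps_G$.

Now restrict these matrices to the row and columns given by Theorem~\ref{thm:main}. The result is a distribution on signed parities that disagrees with $G$ with probability less than $\eps_G$ at every $\sigma$. This contradicts the definition of $\eps_G$.
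\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
The lower bound is Lemma~\ref{lem:finite} with $N=1$. For the upper bound, use the feature map of Lemma~\ref{lem:upper}. For any $P$ and $\mu$, a signed parity drawn from the optimal distribution has expected error at most $\eps_G$, so some signed parity has error at most $\eps_G$. The stated values of $\eps_G$ come from Lemma~\ref{lem:bent}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Choose $\xi>0$ with $\eps':=\eps/(1-\xi)<\eps_G$. Condition the distribution of $\varphi$ on a finite set of maps of total probability at least $1-\xi$. For every $P$ and $\mu$, the expected error is then at most $\eps'$. If the dimension were at most $2^{cd/k^2}-1$, restricting these maps to $\Dom_M$ for large $M$ would contradict Lemma~\ref{lem:finite}.
\end{proof}

\subsection{Boolean Combinations}

\begin{proof}[Proof of Corollary~\ref{cor:boolean}]
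Item~3 implies item~2 by Lemma~\ref{lem:upper}. Item~2 implies item~1 once $(d+1)^k\le2^{cd/k^2}$. Item~1 implies item~3 by restricting to the row and columns given by Theorem~\ref{thm:main}.

A decision tree of depth $k-1$ is a Boolean function of the fewer than $2^k$ queries at its nodes. If such a tree computed the intersection of $k$ halfspaces, the equivalence would give a parity decision tree of depth $k-1$ for the AND of $k$ bits. Each nonempty leaf of that tree is an affine subspace of $\mathbb F_2^k$ with at least two points. This is impossible, because AND accepts exactly one point.

Similarly, an intersection of signed parities on two bits accepts either no points or an affine subspace of $\mathbb F_2^2$. It therefore cannot accept exactly three points, as the OR of two bits does.
\end{proof}

\begin{thebibliography}{APPRS05}

\bibitem[ABR96]{ABR96}
C.~Andradas, L.~Br\"ocker, and J.~M. Ruiz. \emph{Constructible Sets in Real Geometry}. Springer, 1996.

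\bibitem[APPRS05]{APPRS05}
N.~Alon, J.~Pach, R.~Pinchasi, R.~Radoi\v{c}i\'c, and M.~Sharir. Crossing patterns of semi-algebraic sets. \emph{J. Combin. Theory Ser. A}, 111(2), 2005.

\bibitem[APS26]{APS26}
J.~Alman, S.~Patel, and R.~A. Servedio. Learning functions of halfspaces. arXiv:2603.08700, 2026.

\bibitem[AW17]{AW17}
J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. In \emph{STOC}, 2017.

\bibitem[Bar98]{Bar98}
F.~Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.}, 134, 1998.

\bibitem[BHKR26]{BHKR26}
R.~Bindua, H.~Hatami, H.~Karimi, and R.~Robere. Lower bounds for approximate sign rank. arXiv:2605.01038, 2026.

\bibitem[BJ26]{BJ26}
M.~Bun and M.~Juvekar. UPP$^{\text{cc}}$ is not closed under intersection. arXiv:2610.37634, 2026.

\bibitem[BMT21]{BMT21}
M.~Bun, N.~S. Mande, and J.~Thaler. Sign-rank can increase under intersection. \emph{ACM Trans. Comput. Theory}, 13(4), 2021.

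\bibitem[CMW25]{CMW25}
B.~Chornomaz, S.~Moran, and T.~Waknine. On reductions and representations of learning problems in Euclidean spaces. In \emph{STOC}, 2025. arXiv:2411.10784.

\bibitem[ES12]{ES12}
G.~Elek and B.~Szegedy. A measure-theoretic approach to the theory of dense hypergraphs. \emph{Adv. Math.}, 231, 2012.

\bibitem[For02]{For02}
J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. Syst. Sci.}, 65(4), 2002.

\bibitem[HHPTZ22]{HHPTZ22}
H.~Hatami, P.~Hatami, W.~Pires, R.~Tao, and R.~Zhao. Lower bound methods for sign-rank and their limitations. In \emph{APPROX/RANDOM}, 2022.

\bibitem[KMS20]{KMS20}
P.~Kamath, O.~Montasser, and N.~Srebro. Approximate is good enough: Probabilistic variants of dimensional and margin complexity. In \emph{COLT}, 2020.

\bibitem[KS11]{KS11}
S.~Khot and R.~Saket. On the hardness of learning intersections of two halfspaces. \emph{J. Comput. Syst. Sci.}, 77(1), 2011.

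\bibitem[Loe75]{Loe75}
P.~A. Loeb. Conversion from nonstandard to standard measure spaces and applications in probability theory. \emph{Trans. Amer. Math. Soc.}, 211, 1975.

\bibitem[Lu26]{Lu26}
S.~Lu. Learning intersections of two halfspaces. arXiv:2612.19653, 2026.

\bibitem[PS86]{PS86}
R.~Paturi and J.~Simon. Probabilistic communication complexity. \emph{J. Comput. Syst. Sci.}, 33(1), 1986.

\bibitem[She13]{She13}
A.~A. Sherstov. The intersection of two halfspaces has high threshold degree. \emph{SIAM J. Comput.}, 42(6), 2013.

\bibitem[Ste93]{Ste93}
E.~M. Stein. \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}. Princeton University Press, 1993.

\bibitem[VC71]{VC71}
V.~N. Vapnik and A.~Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. \emph{Theory Probab. Appl.}, 16(2), 1971.

\end{thebibliography}

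\end{document}
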